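\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\renewcommand{\d}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\En}{\mathcal E}
\newcommand{\by}{\mathbf y}
\newcommand{\diam}{\mathsf{diam}}
\newcommand{\ctr}{\mathsf c}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title{Layered clusters and the smallest gaps of Coulomb gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

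\begin{abstract}
Poisson limits are obtained for the smallest gaps of Coulomb gases outside the determinantal case. For the planar gas in a regular potential, at any inverse temperature $0<\beta\le2$, the gaps multiplied by $n^{1/2+1/(2+\beta)}$ converge to a Poisson process whose intensity depends on the potential only through the equilibrium density. In every dimension $d\ge2$ and for every $\beta>0$, a Poisson limit holds after normalization by an explicit count taken from the configuration itself. Both results extend to the tightest clusters of $k$ particles, with independent limits for different $k$. The proof reads the extreme layer of clusters from a deeper layer. To identify the intensity, we show that the free energy of the planar gas has a unique minimizer for $0<\beta\le2$.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a system of repelling particles is how close two of them come to each other. The standard such system in $\R^d$, $d\ge2$, is the \emph{Coulomb gas}. It is the random vector $(z_1,\dots,z_n)\in(\R^d)^n$ with density proportional to
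\begin{equation}\label{e:gas}
\exp\bigg(-\beta n^{2/d-1}\Big[\sum_{i<j}g(z_i-z_j)+\frac n2\sum_{i=1}^nV(z_i)\Big]\bigg),
\qquad
g(z)=\begin{cases}-\log|z|,&d=2,\\ |z|^{2-d},&d\ge3,\end{cases}
\end{equation}
where $\beta>0$ is the inverse temperature and $V$ is a confining potential. When $d=2$ and $\beta=2$, the gas is determinantal, and $V(z)=|z|^2$ gives the eigenvalues of a complex Ginibre matrix.

For log-gases on the line and the circle, Poisson limits for the smallest gaps were proved in \cite{BB,FTW,FW,FLY}, among other works. In the plane, they were obtained by Shi and Jiang \cite{SJ} for complex Ginibre matrices and by Charlier \cite{Charlier} for general potentials at $\beta=2$; see also \cite{LM} for real Ginibre matrices. These proofs rest on determinants, Pfaffians or Selberg-type integrals. No such structure is known for \eqref{e:gas} at a general temperature. Separation estimates at low temperature appear in \cite{Ameur,AR}. At fixed $\beta$, the strongest result we know is due to Thoma \cite{Thoma}, who found the order of the smallest gaps in every dimension and proved tightness after rescaling. To our knowledge, the limit law has been open for every $(d,\beta)\ne(2,2)$.

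In this paper, we solve this problem for $d=2$ and all $0<\beta\le2$. In particular, for a regular potential with equilibrium density $\rho$,
\begin{equation}\label{e:intro}
\lim_{n\to\infty}\Pr\Big(n^{\frac12+\frac1{2+\beta}}\min_{i\ne j}|z_i-z_j|>t\Big)
=\exp\Big(-\frac{\pi c_{\beta,2}}{2+\beta}\,t^{2+\beta}\int\rho(z)^{2+\beta/2}\,\d z\Big),
\end{equation}
where $c_{\beta,2}\in(0,\infty)$ depends only on $\beta$. For all other $(d,\beta)$, we determine the limit law up to one random factor, which can be computed from the configuration. Ratios of the smallest gaps in the plane therefore have explicit limits at every temperature.

Our study of clusters of every order is motivated by the layered Hill estimator of Kang and Owada \cite{KO}. They consider a Poisson sample from a heavy-tailed density $f$. By the Mecke formula, a tight cluster of $k$ sample points acts as a single point of density proportional to $f^k$. Clusters of different orders then occupy separate layers, are asymptotically independent, and carry the same tail parameter. Information that is unavailable in the outermost layer can thus be recovered from a deeper one. The layered structure itself goes back to \cite{ABW,OA}.

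To see a similar structure in \eqref{e:gas}, freeze all but $k$ particles. Each remaining particle feels a weight $W$ created by the frozen ones, and a tight cluster feels $W^k$. We cannot compute the average of $W^k$, but the same average governs clusters of every small diameter. We therefore sort the clusters into layers by diameter and use three of them. The extreme layer holds $O(1)$ clusters and is the object of study. An intermediate layer holds about $\sqrt n$ clusters and supplies the normalization. A deep layer holds a small multiple of $n$ clusters and is an ordinary local statistic. A formula of Mecke type, which requires no independence or decay of correlations, links the three.

For the deep layer we need a law of large numbers. Lebl\'e and Serfaty \cite{LS} showed that local statistics concentrate near the minimizers of a free energy. The minimizer is unique for the one-dimensional log-gas \cite{EHL}. We prove that it is also unique in the plane for $0<\beta\le2$, using the fact that $|x-y|^\beta$ is conditionally negative definite in this range.

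Several other ideas are borrowed. Treating a close pair as a double charge is central to \cite{FW}. Lemma \ref{l:moments} and the upper bound in Lemma \ref{l:fuse} are versions of estimates in \cite{Thoma}, and we prove them by the isotropic averaging method of that paper. On finite ground sets, a bound like Proposition \ref{p:conc} follows from the theory of strongly log-concave measures \cite{ALOV,CGM}. Our proof adapts the trickle-down argument of \cite{Oppenheim} and the entropic independence of \cite{AJKPV} to the continuum. For lattice systems, the passage from concentration to uniqueness appears in \cite{CMRU}.

Section \ref{sec:def} defines the layers, Section \ref{sec:results} states the results, and Section \ref{sec:proofs} contains all proofs. The Appendix records the theorem of \cite{LS}, the only substantial result that we use without proof.

Two limitations should be stated. First, for $d=2$ with $\beta>2$, and for $d\ge3$, we do not prove that the normalization is asymptotically non-random. In the plane, Theorem \ref{t:planar} shows that coexistence of phases is the only possible obstruction for regular potentials. Simulations suggest a freezing transition near $\beta=140$ \cite{CLWH}, so coexistence may really occur. Second, we have no closed form for $c_{\beta,2}$ unless $\beta=2$.

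We write $B(x,r)$ for a Euclidean ball, $s_{d-1}$ for the area of the unit sphere in $\R^d$, and $(n)_k=n(n-1)\cdots(n-k+1)$. For a measure $M$, we put $M(a)=\int a\,\d M$ and denote its total mass by $|M|$. The supremum norm is $\|\cdot\|$, and $\Rightarrow$ means convergence in law.

\section{Layered cluster processes}\label{sec:def}

Fix $d\ge2$ and $\beta>0$. The following condition is always in force. It makes \eqref{e:gas} integrable for large $n$.
\begin{itemize}
\item[(V1)] $V\in C^2(\R^d)$, and $\liminf_{|z|\to\infty}V(z)/\log|z|$ is greater than $2$ if $d=2$, and is positive if $d\ge3$.
\end{itemize}
When $d=2$, the equilibrium measure $\mu_V$ is the probability measure minimizing $\iint g(x-y)\,\mu(\d x)\mu(\d y)+\int V\,\d\mu$. Its support $\Sigma$ is compact. To identify the limiting intensity, we use one more condition.
\begin{itemize}
\item[(V2)] $V$ is $C^3$ near $\Sigma$, $\Delta V>0$ on $\Sigma$, and $\partial\Sigma$ is a finite union of disjoint $C^1$ Jordan curves.
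\end{itemize}
In this case $\mu_V$ has density $\rho=(4\pi)^{-1}\Delta V\,\1_\Sigma$. The basic example is $V(z)=|z|^2$, for which $\rho=1/\pi$ on the unit disc.

We work with the rescaled configuration $\X_n:=\{n^{1/d}z_1,\dots,n^{1/d}z_n\}$. A \emph{$k$-cluster} is a subset $\Y=\{y_1,\dots,y_k\}$ of $\X_n$, where $k\ge2$. Its center and energy are
$$
\ctr(\Y):=\frac1k\sum_{i=1}^ky_i,\qquad \En(\Y):=\sum_{i<j}g(y_i-y_j).
$$
Define
\begin{equation}\label{e:vk}
v_k(t):=\frac1{k!}\int_{(\R^d)^{k-1}}e^{-\beta\En(0,\mathbf w)}\,\1\{\diam(0,\mathbf w)\le t\}\,\d\mathbf w,\qquad t\ge0 .
\end{equation}
This function increases continuously and strictly from $0$ to $\infty$. We call $v(\Y):=v_k(\diam\,\Y)$ the \emph{level} of $\Y$. In the plane, scaling gives
\begin{equation}\label{e:vk2}
v_k(t)=v_k(1)\,t^{\gamma_k},\qquad \gamma_k:=(k-1)\Big(2+\frac{\beta k}2\Big),\qquad v_2(t)=\frac{\pi t^{2+\beta}}{2+\beta}.
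\end{equation}
For $d\ge3$, polar coordinates and l'H\^opital's rule give
\begin{equation}\label{e:vk3}
v_2(t)\sim\frac{s_{d-1}}{2\beta(d-2)}\,t^{2d-2}\exp(-\beta t^{2-d}),\qquad t\to0 .
\end{equation}

\begin{definition}[Extreme layer]
For $k\ge2$, define the point process
$$
\Xi_{k,n}:=\sum_{\Y\subset\X_n,\,|\Y|=k}\delta_{(n^{-1/d}\ctr(\Y),\ nv(\Y))}\qquad\text{on }\R^d\times[0,\infty).
$$
Let $D_{k,n}(1)\le D_{k,n}(2)\le\cdots$ be the ordered diameters of the $k$-clusters.
\end{definition}

Thus $n^{-1/d}D_{2,n}(j)$ is the $j$th smallest gap of the gas.

\begin{definition}[Intermediate layer]
For $k\ge2$, define the finite random measure
$$
M_{k,n}:=\frac1{\sqrt n}\sum_{\Y\subset\X_n,\,|\Y|=k}\1\{v(\Y)\le n^{-1/2}\}\,\delta_{n^{-1/d}\ctr(\Y)}\qquad\text{on }\R^d.
$$
\end{definition}

We use the vague topology for $\Xi_{k,n}$ and the weak topology for $M_{k,n}$. By Lemma \ref{l:confine}, all the $z_i$ lie in a fixed ball with probability tending to one, so no clusters escape to spatial infinity.

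\section{Asymptotic properties of the layered cluster processes}\label{sec:results}

\subsection{Poisson limit at every temperature}

The first theorem says that the intermediate layer determines the law of the extreme layer.

\begin{theorem}\label{t:cox}
Let $d\ge2$, $\beta>0$ and $K\ge2$, and assume (V1). The sequence $(\Xi_{k,n},M_{k,n})_{k=2}^K$ is tight. Every subsequential limit $(\Xi_k,M_k)_{k=2}^K$ has the following properties.

$(i)$ Almost surely $|M_k|\ge c_*$ for all $k$, where $c_*=c_*(d,\beta,V,K)>0$.

$(ii)$ Conditionally on $(M_k)_{k=2}^K$, the processes $\Xi_2,\dots,\Xi_K$ are independent Poisson processes, and $\Xi_k$ has intensity $M_k(\d z)\,\d u$.
\end{theorem}

Normalizing by $|M_{k,n}|$ removes the need for subsequences. Let $\Gamma_{k,1}<\Gamma_{k,2}<\cdots$, for $k\ge2$, be the points of independent unit-rate Poisson processes on $[0,\infty)$.

\begin{corollary}\label{c:self}
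Under the assumptions of Theorem \ref{t:cox}, for every $m\ge1$,
\begin{equation}\label{e:self}
\Big(n\,|M_{k,n}|\,v_k\big(D_{k,n}(j)\big)\Big)_{2\le k\le K,\ j\le m}\Rightarrow(\Gamma_{k,j})_{2\le k\le K,\ j\le m},\qquad n\to\infty .
\end{equation}
$(i)$ If $d=2$, the ratios $D_{k,n}(j)/D_{k,n}(m+1)$, $j\le m$, converge jointly to $(\Gamma_{k,j}/\Gamma_{k,m+1})^{1/\gamma_k}$. In particular, the analogues of the layered Hill estimators satisfy
$$
\bigg(\frac1m\sum_{j=1}^m\log\frac{D_{k,n}(m+1)}{D_{k,n}(j)}\bigg)_{k=2}^K\Rightarrow\Big(\frac{\Gamma_{k,m}}{m\gamma_k}\Big)_{k=2}^K .
$$
$(ii)$ If $d\ge3$, then
$$
\beta D_{2,n}(1)^{2-d}-\log n+\frac{2d-2}{d-2}\log\log n-\log\Big(\frac{s_{d-1}\beta^{d/(d-2)}}{2(d-2)}\,|M_{2,n}|\Big)
$$
converges in law to the standard Gumbel distribution.
\end{corollary}

\subsection{Non-random normalization}

Now let $d=2$. For $\beta\le2$, symmetric functions of the gas obey the bounded differences inequality, with the same constant as for independent points.

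\begin{proposition}\label{p:conc}
Let $d=2$ and $0<\beta\le2$. Let $F$ be a bounded, measurable, symmetric function of $(z_1,\dots,z_n)$ that changes by at most $\delta$ when one particle is moved. Then
$$
\Pr(|F-\E F|\ge t)\le2\exp\Big(-\frac{2t^2}{n\delta^2}\Big),\qquad t>0 .
$$
\end{proposition}

Let $\mathfrak M_\beta$ be the set of minimizers of the free energy of \cite{LS} among stationary planar point processes of intensity one. This set is non-empty and does not depend on $V$; see Theorem \ref{t:LS}.

\begin{theorem}\label{t:unique}
For $0<\beta\le2$, the set $\mathfrak M_\beta$ has exactly one element.
\end{theorem}

We say that $\beta$ is a \emph{single-phase} value if all elements of $\mathfrak M_\beta$ have the same law after an independent uniform rotation about the origin. By Theorem \ref{t:unique}, every $\beta\in(0,2]$ is a single-phase value.

\begin{theorem}\label{t:planar}
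Let $d=2$ and $K\ge2$.

$(i)$ Let $0<\beta\le2$, or more generally let $\beta$ be a single-phase value. There are constants $c_{\beta,k}\in(0,\infty)$, depending only on $\beta$ and $k$, such that for every $V$ satisfying (V1) and (V2),
$$
(\Xi_{k,n})_{k=2}^K\Rightarrow(\Xi_k)_{k=2}^K,\qquad n\to\infty,
$$
where the $\Xi_k$ are independent Poisson processes with intensities $c_{\beta,k}\,\rho(z)^{1+\gamma_k/2}\,\d z\,\d u$. In particular, \eqref{e:intro} holds.

$(ii)$ Let $0<\beta\le2$ and assume only (V1). Then the measures $M_k$ in Theorem \ref{t:cox} are non-random. Hence every subsequential limit of $(\Xi_{k,n})_{k=2}^K$ consists of independent Poisson processes.
\end{theorem}

\begin{remark}
The proof identifies $c_{\beta,k}$ as the coefficient of $\prod_{i<j}|y_i-y_j|^\beta$, in an averaged sense, in the $k$-point function of the minimizer near the diagonal. The Ginibre process belongs to $\mathfrak M_2$ by \cite{LS}, so Theorem \ref{t:unique} characterizes it as the only minimizer at $\beta=2$. Its two-point function $1-e^{-\pi|y_1-y_2|^2}$ gives $c_{2,2}=\pi$. The right side of \eqref{e:intro} then becomes $\exp(-\frac{\pi^2}4t^4\int\rho^3)$, in agreement with \cite{Charlier}.
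\end{remark}

\section{Proof of the Results}\label{sec:proofs}

The letter $C$ stands for a finite constant that may change from line to line. It may depend on $d,\beta,V,K$ and on other fixed parameters and test functions, but not on $n$, which is always taken large. An event is \emph{overwhelming} if its complement has probability $O(n^{-A})$ for every $A$. All counts below are bounded by a power of $n$, so such complements can be discarded in expectations. We write $N(x,R):=|\X_n\cap B(x,R)|$.

\begin{lemma}\label{l:confine}
There is $R_0$ such that $\{\max_i|z_i|\le R_0\}$ is overwhelming. Moreover, there is a potential with bounded second derivatives, satisfying (V1), whose gas is within $O(n^{-A})$ of \eqref{e:gas} in total variation for every $A$.
\end{lemma}

\begin{proof}
Given $z_2,\dots,z_n$, the density of $z_1$ is proportional to $\exp(-\beta n^{2/d}\zeta)$, where $\zeta(z)=n^{-1}\sum_{j\ge2}g(z-z_j)+V(z)/2$. Let $\bar\zeta$ be the average of $\zeta$ over $B(0,1)$. By Jensen's inequality, this conditional density is at most $C\exp(-\beta n^{2/d}(\zeta(z)-\bar\zeta))$.

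If $d\ge3$, the average of $g(\cdot-y)$ over $B(0,1)$ is bounded in $y$, and $g\ge0$. If $d=2$, this average is at most $C-\log(1+|y|)$, while $-g(z-y)\le\log(1+|z|)+\log(1+|y|)$. Hence, by (V1), there are $\vep>0$ and $R_0\ge2$ such that
\begin{equation}\label{e:confine}
\zeta(z)-\bar\zeta\ \ge\ \tfrac12V(z)-\1\{d=2\}\log(1+|z|)-C_0\ \ge\ \vep\log|z|,\qquad|z|\ge R_0,
\end{equation}
where $C_0$ depends only on $d$ and the restriction of $V$ to $B(0,1)$. Integration and a union bound prove the first claim.

Let $\chi_0$ be a smooth, compactly supported function with values in $[0,1]$ that equals $1$ on $B(0,R_0)$. For large $C_1$, the potential $\chi_0V+(1-\chi_0)(C_1+|z|^2)$ also satisfies \eqref{e:confine}. It has bounded second derivatives. The two gases have the same law conditionally on $\max_i|z_i|\le R_0$, which proves the second claim.
\end{proof}

We may therefore assume in all estimates that $V$ has bounded second derivatives. The labelled points of $\X_n$ have density
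$$
p(x_1,\dots,x_n)=Z^{-1}\exp\Big(-\beta\En(x_1,\dots,x_n)-\sum_iU(x_i)\Big),\qquad U(x):=\tfrac\beta2n^{2/d}V(n^{-1/d}x),
$$
and the second derivatives of $U$ are bounded uniformly in $n$.

\begin{lemma}\label{l:moments}
For all fixed $R>0$ and $m\ge1$,
$$
\sup_x\E\big[N(x,R)^m\big]\le C,\qquad\int_{\R^d}\E\big[N(x,R)^m\big]\,\d x\le Cn .
$$
\end{lemma}

\begin{proof}
Let $2\le m\le n$ and $x_1,\dots,x_m\in B(x,R)$. Displace these $m$ points by independent vectors $\xi_1,\dots,\xi_m$, uniform on $B(0,8R)$, and average $\log p$ over the displacements. Since $g$ is superharmonic, the interaction between a displaced point and a fixed point does not increase on average. Each $U(x_i)$ increases by at most $CR^2$ on average.

Since $g$ is radially decreasing, the mean interaction between two displaced points is at most the average of $g$ over $B(0,8R)$. That average is $\frac12-\log(8R)$ if $d=2$, and $\frac d2(8R)^{2-d}$ if $d\ge3$. As $|x_i-x_j|\le2R$, it is at most $g(x_i-x_j)-c_dR^{2-d}$ for some $c_d>0$. Jensen's inequality gives
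$$
p(x_1,\dots,x_n)\le\theta^m\,\E_\xi\big[p(x_1+\xi_1,\dots,x_m+\xi_m,x_{m+1},\dots,x_n)\big],
$$
where $\theta=\theta(m,R):=\exp(CR^2-\beta c_dR^{2-d}m/4)$ and $C$ does not depend on $m$ or $R$. Integrating, we obtain
$$
\E\big[(N(x,R))_m\big]\le\theta^m\,\E\big[(N(x,9R))_m\big],
$$
which is also trivially true for $m>n$.

Take $R_j=9^j$ and $m_j=9^{dj}m$. If $m$ is large enough, then $\theta(m_j,R_j)\le9^{-d}/2$ for all $j\ge0$. Let $a_j$ be the $L^{m_j}$-norm of $N(x,R_j)$. Since $((N-m)\vee0)^m\le(N)_m\le N^m$, we get $a_j\le m_j+9^{-d}a_{j+1}/2$. As $a_j\le n$, iteration yields $a_0\le2m$. Covering $B(x,R)$ by unit balls proves the first bound.

For the second bound, apply the first one when $|x|\le R_0n^{1/d}+R$. The integral over the remaining $x$ vanishes on the event of Lemma \ref{l:confine}, and it is always at most $Cn^m$.
\end{proof}

Let $\mathcal G_n$ be the event that $\max_i|z_i|\le R_0$ and that every closed unit ball contains at most $n^{1/(4K)}$ points of $\X_n$. By the last two lemmas and a union bound over $O(n)$ balls of radius $2$, this event is overwhelming. On $\mathcal G_n$,
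\begin{equation}\label{e:degree}
\text{each point lies in at most $Cn^{1/4}$ clusters of at most $K$ points and diameter at most $1$.}
\end{equation}

\subsection{A Mecke formula for tight clusters}

Fix $k\ge2$. For $\mathbf x'=(x_{k+1},\dots,x_n)$, put
\begin{align*}
W(y)&:=\exp\Big(-U(y)-\beta\sum_{j>k}g(y-x_j)\Big),\\
\sigma(\d\mathbf x')&:=\frac{(n)_k}Z\exp\Big(-\beta\En(\mathbf x')-\sum_{j>k}U(x_j)\Big)\d\mathbf x' .
\end{align*}
For a bounded measurable function $G$ on finite configurations, which may depend on $n$, define
$$
\Psi_G(\by):=\int G(\mathbf x')\prod_{i=1}^kW(y_i)\,\sigma(\d\mathbf x'),\qquad
\Phi_{k,G}(z):=\Psi_G(n^{1/d}z,\dots,n^{1/d}z).
$$
By exchangeability, for bounded measurable $h$,
\begin{equation}\label{e:campbell}
\E\sum_{\by\in(\X_n)^k_{\ne}}h(\by)\,G(\X_n\setminus\by)=\int h(\by)\,e^{-\beta\En(\by)}\,\Psi_G(\by)\,\d\by ,
\end{equation}
where the sum runs over ordered $k$-tuples of distinct points. The next lemma allows us to replace $\prod_iW(y_i)$ by the $k$th power of a single value of $W$. Put $b_k(x):=\E[N(x,2k+3)^{k+1}]$, so that $\int b_k\le Cn$.

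\begin{lemma}\label{l:fuse}
If $0<t\le1$ and $|y_i-x|\le t$ for $i=1,\dots,k$, then
$$
|\Psi_G(\by)|\le C\|G\|\,b_k(x),\qquad
|\Psi_G(\by)-\Psi_G(x,\dots,x)|\le\frac{C\|G\|\,b_k(x)}{\log(e/t)},
$$
with $C$ independent of $t$, $x$, $\by$ and $G$.
\end{lemma}

\begin{proof}
Let $S:=\sup_{B(x,3)}W$, and let $N$ be the number of points of $\mathbf x'$ in $B(x,3)$. For a large constant $\kappa$, the function $\log W(y)+\kappa|y-x|^2$ is subharmonic, and hence so is its exponential. The Poisson kernel bound then gives $S\le C\int_{A_i}W$ for each of the annuli
$$
A_i:=\{y:2i+2<|y-x|<2i+3\},\qquad i=1,\dots,k.
$$
These annuli are at mutual distance at least $1$, so $e^{-\beta\En}\ge1/C$ on $A_1\times\dots\times A_k$. Therefore
$$
S^k\le C\int_{A_1\times\dots\times A_k}e^{-\beta\En(\mathbf w)}\prod_{i=1}^kW(w_i)\,\d\mathbf w .
$$
Multiplying by $N+1$, integrating against $\sigma$ and using \eqref{e:campbell}, we find
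\begin{equation}\label{e:Sk}
\int(N+1)\,S^k\,\d\sigma\le Cb_k(x).
\end{equation}
This proves the first bound.

For the second, write $W=Qe^H$, where
$$
Q(y):=\exp\Big(-\big[U(y)-U(x)-\nabla U(x)\cdot(y-x)\big]\Big)\prod_{j>k:\ x_j\in B(x,3)}e^{-\beta g(y-x_j)} .
$$
Then $H$ is harmonic in $B(x,3)$. Put $\alpha=\beta\wedge1$. On $B(x,3)$, each of the $N+1$ factors of $Q$ has supremum and $\alpha$-H\"older constant at most $C$, and its logarithm has $L^1$-norm at most $C$. Thus the supremum and the $\alpha$-H\"older constant of $Q$ are at most $e^{C(N+1)}$. Moreover, the mean value property on unit balls gives
$$
H\le H^*:=\log S+C(N+1)\qquad\text{on }B(x,2).
$$
The gradient estimate for the non-negative harmonic function $H^*-H$ shows that $|\nabla H|\le d\,(H^*-H)$ on $B(x,1)$. Hence $|\nabla e^H|\le d\,e^{H^*}$ there. Since also $0\le W\le S$, for $|y-x|\le t$ we have
$$
|W(y)-W(x)|\le S\min\big(1,\,t^\alpha e^{C(N+1)}\big)\le\frac{C(N+1)\,S}{\log(e/t)} .
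$$
The last step follows by considering separately whether or not $e^{C(N+1)}\le t^{-\alpha/2}$. Consequently $|\prod_iW(y_i)-W(x)^k|\le C(N+1)S^k/\log(e/t)$, and \eqref{e:Sk} completes the proof.
\end{proof}

For $0<s\le v_k(1)$, put $\omega_k(s):=1/\log(e/v_k^{-1}(s))$. This tends to $0$ as $s\to0$.

\begin{lemma}\label{l:mecke}
$(i)$ We have $\int|\Phi_{k,G}|\le C\|G\|$. Let $h$ be bounded and measurable on $\R^d\times[0,\infty)$, with $h(z,u)=0$ for $u>1$. Then, uniformly in $h$, $G$ and $0<s\le v_k(1)$,
\begin{multline*}
\frac1{ns}\,\E\sum_{\Y\subset\X_n,\,|\Y|=k}h\Big(\frac{\ctr(\Y)}{n^{1/d}},\frac{v(\Y)}s\Big)\,G(\X_n\setminus\Y)\\
=\iint h(z,u)\,\Phi_{k,G}(z)\,\d u\,\d z+O\big(\|h\|\,\|G\|\,\omega_k(s)\big).
\end{multline*}
$(ii)$ If $G\ge0$, then for every $R>0$,
$$
\frac1{nv_k(R)}\,\E\sum_{\Y\subset\X_n,\,|\Y|=k}\1\{\diam\,\Y\le R\}\,G(\X_n\setminus\Y)\le\int\Phi_{k,G}(z)\,\d z .
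$$
$(iii)$ Fix $T>0$, and call a cluster $\Y$ \emph{extreme} if $|\Y|\le K$ and $v(\Y)\le T/n$. The expected number of extreme clusters is bounded. The expected number of pairs of distinct extreme clusters that intersect tends to $0$.
\end{lemma}

\begin{proof}
$(i)$ The first claim follows from Lemma \ref{l:fuse} and $\int b_k\le Cn$. For the second, apply \eqref{e:campbell} and change variables to $x=\ctr(\by)$ and $w_i=y_{i+1}-y_1$. The Jacobian is $1$. On the support of the integrand, each $y_i$ is within $v_k^{-1}(s)$ of $x$, so Lemma \ref{l:fuse} lets us replace $\Psi_G(\by)$ by $\Psi_G(x,\dots,x)$. By \eqref{e:vk}, the map $\mathbf w\mapsto v_k(\diam(0,\mathbf w))$ sends the measure $(k!)^{-1}e^{-\beta\En(0,\mathbf w)}\d\mathbf w$ to Lebesgue measure on $[0,\infty)$. After the substitution $x=n^{1/d}z$, this gives the main term. The error is at most $C\|h\|\|G\|\,\omega_k(s)\,n^{-1}\int b_k$.

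$(ii)$ The inequality $\prod_iW(y_i)\le k^{-1}\sum_iW(y_i)^k$ gives $\Psi_G(\by)\le k^{-1}\sum_i\Psi_G(y_i,\dots,y_i)$. Insert this in \eqref{e:campbell}. In the $i$th term, integrate first over the variables other than $y_i$, and use \eqref{e:vk}.

$(iii)$ The first claim is $(i)$ with $G=1$ and $s=T/n$. Extreme clusters have diameter at most $\delta_n:=\max_{k\le K}v_k^{-1}(T/n)\to0$. Given two distinct ones that intersect, label them so that $\Y'\not\subset\Y$. Put $k=|\Y|$ and $\ell=|\Y'\setminus\Y|\ge1$. Their union has diameter at most $2\delta_n\le1$. Since $g\ge0$ on the unit ball, $\En(\Y\cup\Y')\ge\En(\Y)$. Apply \eqref{e:campbell} to the $k+\ell$ points of the union, and use the first bound of Lemma \ref{l:fuse} with $x=y_1\in\Y$. For each $k$ and $\ell$, the expected number of pairs is at most
$$
C\int b_{k+\ell}(y_1)\,\d y_1\cdot\frac Tn\cdot\delta_n^{d\ell}\le C\delta_n^{d\ell}\to0 .\qedhere
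$$
\end{proof}

The main term in $(i)$ does not depend on the level $s$. We now use this to compare different layers within the same configuration. Let $\eta$ be either $\eta_0(u):=\1\{u\le1\}$ or $\eta_1(u):=2\max(1-u,0)$. Both have integral one over $[0,\infty)$. Set
$$
M^{s,\eta}_{k,n}:=\frac1{ns}\sum_{\Y\subset\X_n,\,|\Y|=k}\eta\big(v(\Y)/s\big)\,\delta_{n^{-1/d}\ctr(\Y)},\qquad n^{-1/2}\le s\le v_k(1).
$$
The choice $s=n^{-1/2}$, $\eta=\eta_0$ gives $M_{k,n}$. By Lemma \ref{l:mecke} $(i)$, $\E|M^{s,\eta}_{k,n}|\le C$ uniformly in $s$.

We regard these measures, and also $\Xi_{k,n}$, as functions of an arbitrary finite configuration, with the parameter $n$ held fixed. Call $G$ \emph{insensitive} if $\|G\|\le C$ and, on $\mathcal G_n$,
$$
|G(\X_n\setminus\Y)-G(\X_n)|\le Cn^{-1/4}\qquad\text{whenever }|\Y|\le K .
$$
By \eqref{e:degree} and $ns\ge\sqrt n$, a bounded Lipschitz function of finitely many variables $M_{k,n}^{s,\eta}(a)$, with $a$ bounded and $k\le K$, is insensitive, uniformly in the levels $s$. For insensitive $G$, Lemma \ref{l:mecke} $(i)$ gives
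\begin{equation}\label{e:insens}
\E\big[M^{s,\eta}_{k,n}(a)\,G(\X_n)\big]=\int a\,\Phi_{k,G}+O\big(\omega_k(s)+n^{-1/4}\big).
\end{equation}

\begin{lemma}\label{l:layers}
Let $a$ be bounded and measurable, and let $\eta,\eta'\in\{\eta_0,\eta_1\}$. Uniformly in $s,s'\in[n^{-1/2},v_k(1)]$,
$$
\E\big|M^{s,\eta}_{k,n}(a)-M^{s',\eta'}_{k,n}(a)\big|\le C\big(\omega_k(s)+\omega_k(s')+n^{-1/4}\big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Let $D$ be the difference. The function $G=(-1)\vee(D\wedge1)$ is insensitive. Apply \eqref{e:insens} to both layers with this $G$, and subtract. The main terms cancel, so
$$
\E\big[|D|\wedge D^2\big]=\E[DG]\le C\big(\omega_k(s)+\omega_k(s')+n^{-1/4}\big).
$$
Finally, $\E|D|\le\E[|D|\wedge D^2]+\E[|D|\wedge D^2]^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:cox} and Corollary \ref{c:self}}

\begin{proof}[Proof of Theorem \ref{t:cox}]
Tightness follows from Lemma \ref{l:confine}, Lemma \ref{l:mecke} $(iii)$ and $\E|M_{k,n}|\le C$. We work along a convergent subsequence.

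\smallskip
\noindent\underline{Proof of $(i)$.}
Choose a constant $R$ such that, for large $n$, the ball $\{|x|\le R_0n^{1/d}\}$ can be partitioned into at most $n/(2k)$ cells of diameter at most $R$. On $\mathcal G_n$, at least $n/2$ points lie in cells containing $k$ or more points. A cell with $m\ge k$ points contains $\binom mk\ge m/k$ clusters of size $k$. Hence there are at least $n/(2k)$ such clusters of diameter at most $R$.

Put $c=(2kv_k(R))^{-1}$ and $G=(c-|M_{k,n}|)\vee0$. This function is non-negative and insensitive. By \eqref{e:insens} and Lemma \ref{l:mecke} $(ii)$,
$$
\E\big[|M_{k,n}|\,G(\X_n)\big]=\int\Phi_{k,G}+o(1)\ge c\,\E[G(\X_n)]+o(1).
$$
Equivalently, $\E[G(\X_n)^2]\to0$. Thus $|M_k|\ge c$ almost surely.

\smallskip
\noindent\underline{Proof of $(ii)$.}
Let $f_2,\dots,f_K\ge0$ be continuous and compactly supported on $\R^d\times[0,\infty)$. Choose $T$ so that they vanish for $u>T$. Put $F_n:=\sum_k\Xi_{k,n}(f_k)$, and let $f(\Y)$ be the contribution of the cluster $\Y$ to $F_n$. Only extreme clusters contribute. Fix $r>0$ and set
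$$
a_{k,r}(z):=\int_0^\infty f_k(z,u)\,e^{-rf_k(z,u)}\,\d u .
$$
Let $\psi_n$ be a fixed, compactly supported Lipschitz function of $|M_{2,n}|,\dots,|M_{K,n}|$ and of finitely many further variables $M_{k,n}(a)$, with $a$ bounded and continuous. Then $\psi_n$ is insensitive. We apply Lemma \ref{l:mecke} $(i)$ to $G:=\psi_ne^{-rF_n}$ in two layers.

First consider the extreme layer. If an extreme cluster $\Y$ meets no other extreme cluster, then $F_n(\X_n)=f(\Y)+F_n(\X_n\setminus\Y)$. By Lemma \ref{l:mecke} $(iii)$ and the insensitivity of $\psi_n$, followed by Lemma \ref{l:mecke} $(i)$ with $s=T/n$,
\begin{equation}\label{e:extreme}
\E\big[F_nG(\X_n)\big]=\E\sum_{\Y}f(\Y)e^{-rf(\Y)}G(\X_n\setminus\Y)+o(1)=\sum_{k=2}^K\int a_{k,r}\,\Phi_{k,G}+o(1).
\end{equation}

Next consider the intermediate layer. Removing a cluster $\Y$ changes $F_n$ only if $\Y$ meets an extreme cluster. By \eqref{e:degree} and Lemma \ref{l:mecke} $(iii)$, the expected number of such $\Y$ counted by $M_{k,n}$ is $O(n^{1/4})$, and each has weight $n^{-1/2}$. Hence Lemma \ref{l:mecke} $(i)$ with $s=n^{-1/2}$ gives
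\begin{equation}\label{e:inter}
\E\big[M_{k,n}(a_{k,r})\,G(\X_n)\big]=\int a_{k,r}\,\Phi_{k,G}+o(1).
\end{equation}

The unknown functions $\Phi_{k,G}$ cancel between \eqref{e:extreme} and \eqref{e:inter}. The variables inside the expectations on the left are bounded continuous functions of $(\Xi_{k,n},M_{k,n})_k$. Let $F$ and $\psi$ denote the limits of $F_n$ and $\psi_n$. Then
$$
\E\big[\psi\,Fe^{-rF}\big]=\E\Big[\psi\,e^{-rF}\sum_kM_k(a_{k,r})\Big].
$$
The variables $\psi$ determine conditional expectations given $(M_k)_k$. Put $L(r):=\E[e^{-rF}\mid(M_k)_k]$, using a regular conditional law. Almost surely,
$$
-L'(r)=L(r)\sum_kM_k(a_{k,r})
$$
for all rational $r>0$, and by continuity for all $r>0$. Since $L(0+)=1$, integration over $(0,1)$ gives
$$
L(1)=\exp\Big(-\sum_{k=2}^K\iint\big(1-e^{-f_k(z,u)}\big)\,M_k(\d z)\,\d u\Big).
$$
This is the joint Laplace functional of independent Poisson processes with the stated intensities.
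\end{proof}

\begin{proof}[Proof of Corollary \ref{c:self}]
Take a subsequence as in Theorem \ref{t:cox}. By Lemma \ref{l:confine}, the projections of the $\Xi_{k,n}$ on the $u$-axis converge jointly with the masses $|M_{k,n}|$. Given $(M_k)_k$, their limits are independent Poisson processes of rates $|M_k|\in(0,\infty)$. The first $m$ points therefore converge as well, which gives \eqref{e:self} along the subsequence. The limit does not depend on the subsequence, so \eqref{e:self} holds.

Part $(i)$ follows from \eqref{e:vk2}, since the ratios $\Gamma_{k,j}/\Gamma_{k,m+1}$, $j\le m$, are the order statistics of $m$ independent uniform variables. For $(ii)$, the sequence $\log(nv_2(D_{2,n}(1)))$ is tight. By \eqref{e:vk3}, $\beta D_{2,n}(1)^{2-d}/\log n\to1$ in probability. Using \eqref{e:vk3} again, the expression in $(ii)$ differs from $-\log(n|M_{2,n}|v_2(D_{2,n}(1)))$ by a term tending to $0$ in probability. The variable $-\log\Gamma_{2,1}$ is standard Gumbel.
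\end{proof}

\subsection{Proof of concentration and uniqueness}

\begin{proof}[Proof of Proposition \ref{p:conc}]
Call $w:\R^2\to[0,\infty)$ a \emph{weight} if it is bounded, measurable and compactly supported, with $\int w>0$. Let $\pi_{n,w}$ be the probability measure with density proportional to $\prod_{i<j}|z_i-z_j|^\beta\prod_iw(z_i)$. The gas is a limit of such measures in total variation, so it suffices to treat $\pi_{n,w}$. The class is closed under conditioning: given that one particle is at $x$, the others have law $\pi_{n-1,w'}$ with $w'=w\,|\cdot-x|^\beta$.

\smallskip
\noindent\underline{Step 1.} We claim that for all $n\ge2$, all weights and all bounded measurable $f$,
\begin{equation}\label{e:neg}
\E[f(z_1)f(z_2)]\le(\E f(z_1))^2 .
\end{equation}
We may assume that $\E f(z_1)=0$.

Let $n=2$, and put $B(f_1,f_2):=\iint|x-y|^\beta f_1(x)f_2(y)w(x)w(y)\,\d x\,\d y$. If $\int f_0w=0$, then $B(f_0,f_0)\le0$. For $\beta<2$, this follows because $|x|^\beta$ is a positive multiple of $\int(1-\cos(\xi\cdot x))|\xi|^{-2-\beta}\,\d\xi$. For $\beta=2$, it follows by continuity. Our assumption means $B(f,1)=0$. Choose a constant $a$ with $\int(f-a)w=0$. Then
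$$
B(f,f)=B(f-a,f-a)-a^2B(1,1)\le0 .
$$

Let $n\ge3$, and assume \eqref{e:neg} for $n-1$ particles and all weights. The operator $Pf(x):=\E[f(z_2)\mid z_1=x]$ is a self-adjoint contraction on the $L^2$-space of the law of $z_1$. Conditioning on $z_3$ and using the induction hypothesis, we get, for every bounded $f$,
$$
\langle f,Pf\rangle=\E[f(z_1)f(z_2)]\le\E\big[(Pf(z_3))^2\big]=\langle f,P^2f\rangle .
$$
Thus $P\le P^2$, and the spectrum of $P$ lies in $[-1,0]\cup\{1\}$. If $Pf=f$, then $\E[(f(z_1)-f(z_2))^2]=0$. The law of $(z_1,z_2)$ is equivalent to $(w\,\d z)^{\otimes2}$, so $f$ is constant. Hence $P\le0$ on the orthogonal complement of the constants, which is \eqref{e:neg}.

\smallskip
\noindent\underline{Step 2.} We claim that if $h$ is positive and $\log h$ is bounded, then
\begin{equation}\label{e:prod}
\E\prod_{i=1}^nh(z_i)\le(\E h(z_1))^n .
\end{equation}
For $t\in[0,1]$, put $h_t=1+t(h-1)$ and $J(t)=\E\prod_ih_t(z_i)$. Let $\E_t$ denote expectation under $\pi_{n,wh_t}$, and let $f=(h-1)/h_t$. Then
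$$
\frac{J'}J=n\,\E_tf(z_1),\qquad\frac{J''}J=n(n-1)\,\E_t[f(z_1)f(z_2)]\le\frac{n-1}n\Big(\frac{J'}J\Big)^2
$$
by \eqref{e:neg}. Hence $J^{1/n}$ is concave, and $J(1)^{1/n}\le1+J'(0)/n=\E h(z_1)$.

\smallskip
\noindent\underline{Step 3.} Write $\pi=\pi_{n,w}$. Let $\nu$ be a symmetric probability measure with $\log(\d\nu/\d\pi)$ bounded. Let $H_j$ be the relative entropy of $\nu$ with respect to $\pi$ for the first $j$ coordinates, with $H_0=0$. Let $h$ be the density of the first marginal of $\nu$ relative to that of $\pi$. The variational formula for relative entropy and \eqref{e:prod} give
$$
H_n\ge\E_\nu\sum_i\log h(z_i)-\log\E_\pi\prod_ih(z_i)\ge nH_1 .
$$
Apply this conditionally on $z_1,\dots,z_j$, and average under $\nu$. By the chain rule, $H_n-H_j\ge(n-j)(H_{j+1}-H_j)$. Equivalently,
$$
H_n-H_{j+1}\ge\frac{n-j-1}{n-j}\,(H_n-H_j),\qquad0\le j\le n-2 .
$$
Iterating, we obtain
\begin{equation}\label{e:tensor}
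H_n\le n\,(H_n-H_{n-1}).
\end{equation}

\smallskip
\noindent\underline{Step 4.} Let $\Lambda(\lambda)=\log\E_\pi e^{\lambda F}$ and $\d\nu=e^{\lambda F-\Lambda(\lambda)}\d\pi$, where $\lambda>0$. Given $z_1,\dots,z_{n-1}$, the function $F$ ranges over an interval of length at most $\delta$. Its conditional variance under any exponential tilt is therefore at most $\delta^2/4$. The conditional relative entropy at parameter $t$ has derivative equal to $t$ times this variance, so $H_n-H_{n-1}\le\lambda^2\delta^2/8$. By \eqref{e:tensor},
$$
\lambda\Lambda'(\lambda)-\Lambda(\lambda)=H_n\le n\lambda^2\delta^2/8 .
$$
Dividing by $\lambda^2$ and integrating gives $\Lambda(\lambda)\le\lambda\E F+n\lambda^2\delta^2/8$. Chernoff's bound, applied to $F$ and $-F$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unique}]
Take $V(z)=|z|^2$. Let $f\ge0$ be continuous with compact support, and put
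$$
\varphi(\mathcal C):=\exp\Big(-\sum_{x\in\mathcal C}f(x)\Big),\qquad F_n:=\frac1\pi\int_{|z|\le1}\varphi(\X_n-\sqrt n\,z)\,\d z .
$$
Moving one particle changes the integrand only on a set of area $O(1/n)$. By Proposition \ref{p:conc}, for every $\vep>0$,
\begin{equation}\label{e:conc}
\Pr(|F_n-\E F_n|\ge\vep)\le2e^{-\vep^2n/C}.
\end{equation}

Let $\X$ have any law in $\mathfrak M_\beta$. The product of the uniform law on the unit disc and the law of $\sqrt\pi\,\X$ is a zero of the rate function in Theorem \ref{t:LS}. Since $\varphi$ is bounded and continuous, the large deviation lower bound gives
$$
\Pr\big(|F_n-\E\varphi(\sqrt\pi\,\X)|<\vep\big)\ge e^{-o(n)} .
$$
For large $n$, this event cannot be contained in the event in \eqref{e:conc}. Hence $|\E F_n-\E\varphi(\sqrt\pi\,\X)|\le2\vep$ eventually. It follows that $\E\varphi(\sqrt\pi\,\X)=\lim_n\E F_n$, whichever minimizer was chosen. All elements of $\mathfrak M_\beta$ thus have the same Laplace functional.
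\end{proof}

\subsection{Proof of Theorem \ref{t:planar}}

Fix $k\le K$, a level $0<s\le v_k(1)$, and a continuous, compactly supported function $a\ge0$. We first express the layer of level $s$ as a local statistic. Let $\chi$ be a continuous radial probability density supported in the unit disc, and set
$$
\varphi_s(\mathcal C):=\frac1s\sum_{\Y\subset\mathcal C,\,|\Y|=k}\eta_1\big(v(\Y)/s\big)\,\chi(\ctr(\Y)),
$$
where points are counted with multiplicity. This function is vaguely continuous and rotation invariant. It depends only on $\mathcal C\cap B(0,2)$, and it is at most $C|\mathcal C\cap B(0,2)|^k$. For $L\in(0,\infty]$, put
$$
I_n(L):=\int_{\R^2}a(z)\,(\varphi_s\wedge L)(\X_n-\sqrt n\,z)\,\d z .
$$
Then $I_n(\infty)=M_{k,n}^{s,\eta_1}(a_n)$, where $a_n(z)=\int a(z-y/\sqrt n)\chi(y)\,\d y$ converges to $a$ uniformly. By Lemma \ref{l:moments}, the second moment of $\varphi_s(\X_n-\sqrt n\,z)$ is bounded uniformly in $z$ and $n$. Therefore
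\begin{equation}\label{e:trunc}
\lim_{L\to\infty}\limsup_{n\to\infty}\E\big|M^{s,\eta_1}_{k,n}(a)-I_n(L)\big|=0 .
\end{equation}
Moreover, Lemma \ref{l:layers} gives
\begin{equation}\label{e:deep}
\lim_{s\to0}\limsup_{n\to\infty}\E\big|M_{k,n}(a)-M^{s,\eta_1}_{k,n}(a)\big|=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:planar} $(i)$]
Let $\X$ have a law in $\mathfrak M_\beta$. For all $s>0$, put $q(s):=\E\varphi_s(\X)\in[0,\infty]$. Since $\beta$ is a single-phase value, $q$ does not depend on the choice of $\X$. By stationarity and \eqref{e:vk2},
\begin{equation}\label{e:scaling}
\E\varphi_s(\lambda^{-1/2}\X)=\lambda^{1+\gamma_k/2}\,q\big(s\lambda^{\gamma_k/2}\big),\qquad\lambda>0 .
\end{equation}

Let $L<\infty$. The part of $I_n(L)$ coming from $z\notin\Sigma$ is at most
$$
\frac{CL}n\,\big|\{i:\operatorname{dist}(z_i,\R^2\setminus\Sigma)\le2/\sqrt n\}\big| .
$$
This tends to $0$ in probability, because the empirical measure converges to $\mu_V$, which gives full mass to the interior of $\Sigma$. The part coming from $z\in\Sigma$ is a continuous function of the tagged empirical field in Theorem \ref{t:LS}. By the single-phase property, this function is constant on the zero set of the rate function. As the rate function is good, the large deviation upper bound gives
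$$
I_n(L)\to\int_\Sigma a(z)\,\E\big[(\varphi_s\wedge L)(\rho(z)^{-1/2}\X)\big]\,\d z\qquad\text{in probability.}
$$
Let $L\to\infty$. By \eqref{e:trunc}, \eqref{e:scaling} and monotone convergence,
\begin{equation}\label{e:lln}
M^{s,\eta_1}_{k,n}(a)\to\int_\Sigma a(z)\,\rho(z)^{1+\gamma_k/2}\,q\big(s\rho(z)^{\gamma_k/2}\big)\,\d z\qquad\text{in probability.}
\end{equation}
The limit is finite, since the expectations of the left side are bounded.

Apply \eqref{e:lln} first to $V(z)=|z|^2$, for which $\rho$ is constant on $\Sigma$. Lemma \ref{l:layers} and Fatou's lemma show that $q(s)-q(s')\to0$ as $s,s'\to0$. Hence
$$
c_{\beta,k}:=\lim_{s\to0}q(s)
$$
exists and is finite. It depends only on $\beta$ and $k$.

For a general $V$, the density $\rho$ is bounded, so we may let $s\to0$ on the right side of \eqref{e:lln}. Together with \eqref{e:deep}, this yields
$$
M_{k,n}(a)\to c_{\beta,k}\int a(z)\,\rho(z)^{1+\gamma_k/2}\,\d z\qquad\text{in probability.}
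$$
Every subsequential limit in Theorem \ref{t:cox} therefore has $M_k(\d z)=c_{\beta,k}\rho(z)^{1+\gamma_k/2}\,\d z$. Part $(i)$ of that theorem gives $c_{\beta,k}>0$, and part $(ii)$ gives the convergence.

Finally, by \eqref{e:vk2}, the event in \eqref{e:intro} says that $\Xi_{2,n}$ has no point with $u\le\pi t^{2+\beta}/(2+\beta)$. The convergence just proved and Lemma \ref{l:confine} give \eqref{e:intro}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:planar} $(ii)$]
For $L<\infty$, moving one particle changes $I_n(L)$ by at most $CL/n$. Proposition \ref{p:conc} gives $\E|I_n(L)-\E I_n(L)|\to0$. By \eqref{e:trunc} and \eqref{e:deep}, which do not use (V2), we get $\E|M_{k,n}(a)-\E M_{k,n}(a)|\to0$. Hence $M_k(a)$ is almost surely constant for every $a$, and Theorem \ref{t:cox} $(ii)$ completes the proof.
\end{proof}

\appendix

\section{Technical Tools from the Theory of Coulomb Gases}

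Let $d=2$ and $\beta>0$. Under (V1), the empirical measure $n^{-1}\sum_i\delta_{z_i}$ converges weakly to $\mu_V$ in probability; see, for example, \cite{HM}.

Let $\mathsf{Conf}$ be the space of locally finite configurations in $\R^2$, with multiplicities allowed, equipped with the vague topology. The \emph{tagged empirical field} is the random probability measure
$$
\overline P_n:=\frac1{\operatorname{area}(\Sigma)}\int_\Sigma\delta_{(z,\ \X_n-\sqrt n\,z)}\,\d z\qquad\text{on }\Sigma\times\mathsf{Conf}.
$$
In \cite{LS}, the free energy of a stationary point process of intensity one is defined as $\beta/2$ times its renormalized Coulomb energy, plus its specific relative entropy with respect to the Poisson process. We need only the following statement about its set $\mathfrak M_\beta$ of minimizers. It is the main theorem of \cite{LS}, with the zeros of the rate function described through the scaling relations for energy and entropy given there. Conditions (V1) and (V2) are a special case of the hypotheses of that paper.

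\begin{theorem}[Lebl\'e and Serfaty \cite{LS}]\label{t:LS}
The set $\mathfrak M_\beta$ is non-empty. Under (V1) and (V2), the laws of $\overline P_n$ satisfy a large deviation principle in the weak topology, at speed $n$, with a good rate function. The rate function vanishes exactly at the measures
$$
\operatorname{area}(\Sigma)^{-1}\,\1_\Sigma(z)\,\d z\ P^z(\d\mathcal C)
$$
such that, for almost every $z\in\Sigma$, $P^z$ is the law of $\rho(z)^{-1/2}\X$ for some point process $\X$ with law in $\mathfrak M_\beta$.
\end{theorem}

\end{document}
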